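\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\update}{\textsc{Update}}
\newcommand{\anch}{\textsc{Anchored}}

\title{Gomory-Hu Trees of Weighted Graphs\\ in Poly-logarithmic Max-Flows, Deterministically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Gomory-Hu tree stores a minimum cut for every pair of vertices of an undirected graph. Abboud, Krauthgamer, Li, Panigrahi, Saranurak, and Trabelsi showed how to build one in $\tO(n^2)$ time, and later work reached $m^{1+o(1)}$ time, first with randomization and then without. These almost-linear algorithms lose a factor $n^{o(1)}$ of their own, which would remain even if max-flow took linear time. For weighted graphs, no reduction to max-flow with poly-logarithmic overhead was known, even a randomized one.

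We give such a reduction, and it is deterministic. For integer weights up to $W$, it builds a Gomory-Hu tree using $O(\log^5 n\cdot\log(nW))$ max-flow calls on graphs with $O(n)$ vertices and $O(m)$ edges, and $\tO(m)$ further time. It needs no tree packing, expander decomposition, or dynamic shortest paths. Instead, it arranges the terminals in $O(\log n)$ layers so that each near-minimum cut contains exactly one terminal of the highest layer it meets, and it uses this terminal to locate the cut.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges, and weights in $\{1,\dots,W\}$. The \emph{All-Pairs Max-Flow} problem asks for the value $\lambda(s,t)$ of a maximum flow, or equivalently of a minimum cut, between every two vertices $s,t$. A classical theorem says that all the answers fit in one tree.

\begin{theorem}[Gomory and Hu \cite{GH61}]
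There is a weighted tree on $V$ such that, for all $s\neq t$, a lightest edge on the tree path from $s$ to $t$ has weight $\lambda(s,t)$, and deleting it splits $V$ into an $(s,t)$-mincut of $G$. Such a tree can be found with $n-1$ max-flow calls.
\end{theorem}

For weighted graphs this bound stood for sixty years, until Abboud, Krauthgamer, Li, Panigrahi, Saranurak, and Trabelsi \cite{AKLPST22} gave a randomized $\tO(n^2)$-time algorithm (see also Zhang \cite{Zha21}). Abboud, Li, Panigrahi, and Saranurak \cite{ALPS23} lowered the time to $m^{1+o(1)}$, and Abboud et al.\ \cite{AKL25} obtained $m^{1+o(1)}$ deterministically.

All these algorithms call max-flow, but they also pack Steiner trees. The almost-linear ones do the packing with dynamic shortest-path structures, and the deterministic one also needs expander decompositions. Each of these tools costs a factor $n^{o(1)}$ that has nothing to do with max-flow. So it has remained open whether a Gomory-Hu tree costs only poly-logarithmically more than one max-flow. We show that it does, for general weighted graphs and without randomness.

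\begin{theorem}\label{thm:main}
There is a deterministic algorithm that computes a Gomory-Hu tree of an undirected graph with weights in $\{1,\dots,W\}$ using $O(\log^5 n\cdot\log(nW))$ max-flow calls and $\tO(m+n)$ additional time. Each call is on an undirected graph with $O(n)$ vertices, $O(m)$ edges, and integer weights at most $n^{O(1)}W$.
\end{theorem}

\paragraph{Remarks:}
1. As in \cite{AKLPST22}, $\tO(\cdot)$ hides factors polynomial in $\log n$ and $\log W$. The max-flow algorithm is arbitrary, and is expected to return an integral maximum flow.\\
2. A Gomory-Hu tree answers every single-pair query, so the number of calls is optimal up to poly-logarithmic factors. A near-linear max-flow algorithm would now give a near-linear Gomory-Hu tree algorithm, deterministic if the former is. The same follows for single-source mincuts and for $k$-edge-connected components.\\
3. With today's max-flow algorithms \cite{CKL22,BCK23} and polynomial weights, the total time is $m^{1+o(1)}$, as in \cite{AKL25}. The gain is that the factor $m^{o(1)}$ is now that of a single max-flow, times a poly-logarithm.

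\subsection{Related Work}

\paragraph{Algorithms.}
Table~\ref{table} lists the closest results. Probst Gutenberg, Kyng, Yuan, and Yuan \cite{PKYY25} announced a randomized reduction to max-flow instances of total size $\tO(m)$ for \emph{unweighted} graphs. For weighted graphs their bound is $\tO(n^2)$. Probst Gutenberg and Yuan \cite{PY25} announced a deterministic version for unweighted graphs that also calls expander decomposition. We quote these two results as their authors state them, and do not use them. Kolmogorov \cite{Kol22} gave a randomized reduction to a different primitive, called ordered cuts.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\hline
Graphs & Type & Running time & Reference\\
\hline
Weighted & deterministic & $(n-1)\cdot T$ & \cite{GH61}\\
Weighted & randomized & $\tO(n^2)+\tO(T)$ & \cite{AKLPST22,Zha21}\\
Unweighted & randomized & $m^{1+o(1)}+\tO(T)$ & \cite{AKLPST22}\\
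Weighted & randomized & $n^{1+o(1)}+\tO(T)$ & \cite{ALPS23}\\
Weighted & deterministic & $m^{1+o(1)}$ & \cite{AKL25}\\
Unweighted & randomized & $\tO(T)$ & \cite{PKYY25}\\
Unweighted & deterministic & $\tO(T)$ and expander decompositions & \cite{PY25}\\
\textbf{Weighted} & \textbf{deterministic} & $\tO(T)$ & \textbf{Theorem~\ref{thm:main}}\\
\hline
\end{tabular}
\caption{Algorithms for Gomory-Hu trees. Here $T\ge m$ is the time for one max-flow on $O(n)$ vertices and $O(m)$ edges.}
\label{table}
\end{table}

\paragraph{Reductions for Easier Problems.}
Poly-logarithmically many max-flows were known to suffice for a $(1+\varepsilon)$-approximate Gomory-Hu tree, using randomization \cite{LP21}. Deterministically, they suffice for a single Steiner mincut, by work of Ding and Li \cite{DL23} that builds on Li and Panigrahi \cite{LP20}.

\paragraph{Ideas We Build On.}
From \cite{AKLPST22} we take the plan of handling one narrow range of cut values at a time. Recursing around a pivot goes back to \cite{BHKP07,AKT20}, and a deterministic pivot was first found in \cite{AKL25}, by a different method. Repeatedly thinning out the terminals is the strategy of \cite{LP20,DL23,AKL25}, where it relies on graph decompositions. Our thinning step uses a ball-packing argument of the kind familiar from the dual of the Lov\'asz--Cherkassky multiflow theorem \cite{Lov76,Che77}.

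We use the Isolating Cuts Lemma \cite{LP20,AKT21}, and an approximate form of the fact that mincuts are closed sets of a residual graph \cite{PQ80}. We also use a three-set inequality from Lov\'asz's problem book \cite{Lov79}, which is a standard tool in the structure theory of minimum and near-minimum cuts (see, e.g., \cite{DV94,Ben95,BKP26}).

\subsection{Overview of Techniques}

\paragraph{Notation.}
A \emph{cut} is a vertex set $S$, and its \emph{value} $\delta(S)$ is the total weight of the edges leaving it. An \emph{$(s,t)$-cut} contains $s$ and not $t$. Cut values are submodular and posimodular:
\[
\delta(A)+\delta(B)\ge\delta(A\cap B)+\delta(A\cup B),\qquad
\delta(A)+\delta(B)\ge\delta(A\setminus B)+\delta(B\setminus A).
\]
So there is a \emph{minimal} $(s,t)$-mincut, contained in all the others. It can be read off a maximum flow in linear time. We write $G/X$ for $G$ with $X$ contracted and parallel edges merged. All graphs are connected. (The components of a disconnected input are solved separately and joined by edges of weight zero.)

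A \emph{flow} $\varphi$ assigns numbers $\varphi(x,y)=-\varphi(y,x)$ to the edges, with no conservation requirement. It is \emph{feasible} if $|\varphi(x,y)|\le w(xy)$ on every edge. The net outflow at $x$ is $\out_\varphi(x)=\sum_y\varphi(x,y)$. The sum of $\out_\varphi$ over a set $S$ equals the net flow across its boundary, which is at most $\delta(S)$ if $\varphi$ is feasible.

\paragraph{Counting Max-Flows.}
A procedure \emph{costs $k$ max-flows} if it is deterministic, makes $k$ calls on graphs with $O(n)$ vertices and $O(m)$ edges, and takes $\tO(m)$ further time. Independent max-flow problems can be solved in one call, by identifying all their sources and all their sinks. Hence several procedures of cost $k$, on graphs with $O(n)$ vertices and $O(m)$ edges \emph{in total}, can run in lockstep at cost $k$. We use this without comment. Some auxiliary edges will have weights that are multiples of $1/40$, and we scale these to integers before each call.

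\paragraph{Layers.}
Most of the paper concerns the following setting.

\begin{definition}
An \emph{instance} $(G,r,U,\tau)$ consists of a graph $G$, a \emph{root} $r$, a set of \emph{terminals} $U\subseteq V\setminus\{r\}$, and an integer $\tau\ge1$ such that $\lambda(v,r)\ge\tau$ for all $v\in U$. A cut is \emph{light} if its value is at most $1.1\tau$, and \emph{very light} if its value is at most $1.05\tau$. We write $S_v$ for the minimal $(v,r)$-mincut.
\end{definition}

Our replacement for tree packing is the following structure, built in Section~\ref{sec:layers}.

\begin{theorem}[Constructing Layers]\label{thm:layers}
Given an instance, at a cost of $O(\log^2 n)$ max-flows one can partition $U$ into nonempty \emph{layers} $D_1,\dots,D_L$ with $L=O(\log n)$, and find feasible flows $\varphi_1,\dots,\varphi_L$ such that
\[
\out_{\varphi_j}(v)=0.9\tau\ \text{ for } v\in D_j,\qquad
\out_{\varphi_j}(x)=0\ \text{ for } x\notin D_{\ge j}\cup\{r\}.
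\]
\end{theorem}

Here $D_{\ge j}=D_j\cup\dots\cup D_L$, and $D_{>j}$ is defined likewise. Summing the net outflow of $\varphi_j$ over a set $Z$ gives
\begin{equation}\label{eq:layer}
\delta(Z)\ge 0.9\tau\cdot|Z\cap D_j|\qquad\text{whenever } Z\cap(D_{>j}\cup\{r\})=\emptyset .
\end{equation}
So a light cut that meets $U$ and avoids $r$ has \emph{exactly one} terminal in the highest layer that it meets. We call this terminal the \emph{top} of the cut.

\paragraph{Anchors.}
Suppose that we know a terminal $a$, the \emph{anchor}, that lies in the cuts we are looking for. Light cuts with a common terminal are very constrained: no three of them can each have a terminal that the other two lack. This lets us search all of them at once, going down the layers (Section~\ref{sec:anchor}).

\begin{theorem}[Single-Source Mincuts Given an Anchor]\label{thm:anchor}
Given an instance and a terminal $a$, let $\mu(v)=\min\{\delta(S): a,v\in S,\ r\notin S\}$. At a cost of $O(\log^3 n)$ max-flows one can find all $v\in U$ with $\mu(v)\le1.1\tau$, and their values $\mu(v)$.
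\end{theorem}

The natural anchor for $S_v$ is its top, but we do not know which terminal that is. Suppose it lies in $D_i$. Then $\varphi_i$ almost saturates the boundary of $S_v$, so little flow can leave $S_v$ in the residual graph of $\varphi_i$. Each terminal of $S_v$ can therefore learn the top by a majority vote among the terminals to which it sends residual flow. This splits the graph into disjoint regions, one for each terminal of $D_i$, and we apply Theorem~\ref{thm:anchor} in each (Section~\ref{sec:ssmc}).

\begin{theorem}[Single-Source Mincuts]\label{thm:ssmc}
Given an instance and a number $z$, at a cost of $O(\log^4 n)$ max-flows one can compute:
\begin{enumerate}
\item[(a)] all $v\in U$ for which $S_v$ is very light, and for these the numbers $\delta(S_v)$ and $|S_v\cap U|$;
\item[(b)] the maximal members of $\{S_v: v\in U,\ S_v\text{ is very light},\ |S_v\cap U|\le z\}$, which are disjoint.
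\end{enumerate}
\end{theorem}

\paragraph{Choosing a Pivot.}
It remains to choose a root whose cuts split the terminals well. Two uses of Theorem~\ref{thm:anchor} and three of Theorem~\ref{thm:ssmc} find one (Section~\ref{sec:pivot}).

\begin{theorem}[Decomposition]\label{thm:decomp}
Let $R\subseteq V$ with $|R|\ge3$, and let $\tau\ge 1$ be an integer with $\lambda(u,v)\ge\tau$ for all distinct $u,v\in R$. At a cost of $O(\log^4 n)$ max-flows one can find $r\in R$ and a family $\mathcal S$ of disjoint cuts with these properties.
\begin{enumerate}
\item[(a)] Each $S\in\mathcal S$ is a $(v,r)$-mincut for some $v\in R$, and $|S\cap R|\le\frac{39}{40}|R|$.
\item[(b)] The set $R'=R\setminus\bigcup\mathcal S$ satisfies $|R'|\le\frac{39}{40}|R|$, or else $\lambda(v,r)>1.05\tau$ for all $v\in R'\setminus\{r\}$.
\end{enumerate}
\end{theorem}

\paragraph{Putting It All Together: Proof of Theorem~\ref{thm:main}.}
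Recall the method of Gomory and Hu \cite{GH61}. It keeps a tree whose nodes are the parts of a partition of $V$, starting with a single part. The \emph{auxiliary graph} $H$ of a part $R$ is $G$ with each subtree hanging off $R$ contracted to one vertex. A \emph{step} takes any $u\ne v$ in $R$ and any $(u,v)$-mincut $S$ of $H$. It replaces $R$ by $R\cap S$ and $R\setminus S$, joins them by an edge of weight $\delta(S)$, and attaches each subtree on the side where its contracted vertex lies. The two new parts have auxiliary graphs $H/(V(H)\setminus S)$ and $H/S$, and the other auxiliary graphs do not change. Any sequence of steps that ends with singleton parts yields a Gomory-Hu tree.

We recurse on triples $(H,R,\tau)$, where $\tau$ is a lower bound on $\lambda_H(u,v)$ for distinct $u,v\in R$. We start with $(G,V,1)$. If $|R|=1$ we stop, and if $|R|=2$ we perform one step. Otherwise we apply Theorem~\ref{thm:decomp} and perform a step for each $S\in\mathcal S$. These steps are legal, because a $(v,r)$-mincut remains one when sets disjoint from it and from $r$ are contracted.

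We then make an \emph{inner} call $(H/(V(H)\setminus S),R\cap S,\tau)$ for each $S\in\mathcal S$. We also make one \emph{outer} call $(H',R',\tau')$, where $H'$ is $H$ with each member of $\mathcal S$ contracted. Here $\tau'=\tau$ if $|R'|\le\frac{39}{40}|R|$, and $\tau'=\lfloor1.05\tau\rfloor+1$ otherwise. These lower bounds are valid by (b), since $\lambda(u,v)\ge\min\{\lambda(u,r),\lambda(v,r)\}$ and contraction does not decrease connectivity. So the output is a Gomory-Hu tree.

Every call shrinks $|R|$ by a factor $\frac{39}{40}$ or raises $\tau$ by a factor $1.05$. While $|R|\ge2$ we have $\tau\le nW$. Hence the recursion has depth $O(\log(nW))$.

Each vertex of $H$ passes to exactly one child call, and each step creates two new vertices. So at most $3n$ vertices ever exist. An edge of $H$ inside some $S\in\mathcal S$ passes to the inner call of $S$, and every other edge passes to the outer call. In addition, the inner graph of $S$ has at most $|S|$ edges to its new vertex, which we charge to their ends in $S$. A vertex enters $O(\log n)$ inner calls in all. Thus every level of the recursion has $O(n)$ vertices and $O(m+n\log n)$ edges.

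Each auxiliary graph has at most $m$ edges, so a level splits into $O(\log n)$ groups with $O(m)$ edges each. A group costs $O(\log^4 n)$ max-flows, which gives the stated bound. All weights that we create are at most $n^{O(1)}W$. Finally, each step leaves two new vertices, which end in the auxiliary graphs of two singleton parts. These parts are the ends of that step's tree edge, so the tree is easily assembled. \qed

\section{Single-Source Mincuts Given an Anchor}\label{sec:anchor}

This section proves Theorem~\ref{thm:anchor}, assuming Theorem~\ref{thm:layers}. We begin with the structural fact behind the algorithm.

\begin{lemma}[Three Cuts]\label{lem:three}
In an instance, there are no three light cuts avoiding $r$ that share a terminal and such that each contains a terminal lying in neither of the other two. Consequently, in a nonempty family of light cuts that avoid $r$ and share a terminal, at most two members cover all the terminals of the union.
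\end{lemma}

\begin{proof}
Any three sets satisfy the inequality \cite[Problem 6.48]{Lov79}
\[
\delta(A)+\delta(B)+\delta(C)\ge
\delta(A\setminus(B\cup C))+\delta(B\setminus(A\cup C))+\delta(C\setminus(A\cup B))+\delta(A\cap B\cap C).
\]
To see this, give each vertex its membership vector in $\{0,1\}^3$. The four sets on the right correspond to the vectors of odd weight. An edge whose ends are at Hamming distance $d$ is counted $d$ times on the left. On the right it is not counted if $d=0$, is counted once if $d=1$, and is never counted more than twice.

For three cuts as in the lemma, the left side is at most $3.3\tau$. Each set on the right contains a terminal and avoids $r$, so the right side is at least $4\tau$, a contradiction. For the last claim, take a minimal subfamily that covers the terminals of the union. Each of its members has a terminal that the others lack.
\end{proof}

A cut is \emph{anchored} if it contains $a$ and avoids $r$. Every anchored cut has value at least $\tau$. The instance is \emph{nested} if for any two light anchored cuts $S,S'$, one of $S\cap U$ and $S'\cap U$ contains the other.

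\paragraph{The Algorithm.}
The algorithm keeps a chain $X_0\subsetneq X_1\subsetneq\dots\subsetneq X_p=V\setminus\{r\}$ of anchored cuts, all light except possibly the last. Two consecutive cuts $X\subsetneq X'$ form a \emph{segment}, and the vertices of $X'\setminus X$ \emph{lie in} it. The \emph{segment graph} is $G$ with $X$ contracted to one vertex and $V\setminus X'$ to another.

For a terminal $v$ in the segment $(X,X')$, call $S$ \emph{admissible for $v$} if $X\cup\{v\}\subseteq S\subseteq X'$. Let $M_v$ be the minimal set among the admissible sets of least value. One max-flow in the segment graph finds it. We say that $v$ is \emph{settled} if $M_v$ is not light or $M_v=X'$. These notions always refer to the current chain.

The procedure $\anch(k)$, for $k\in\{1,2\}$, keeps estimates $\tilde\mu(v)$ that start at $\infty$. The operation $\update(v,x)$ replaces $\tilde\mu(v)$ by $\min\{\tilde\mu(v),x\}$.

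\begin{enumerate}
\item\label{step:init} Compute an $(a,r)$-mincut $X_0$. If it is not light, stop. Otherwise run $\update(v,\delta(X_0))$ for all $v\in U\cap X_0$. If $U\subseteq X_0$, stop. Start with the chain $X_0\subsetneq V\setminus\{r\}$.

\item\label{step:layers} Apply Theorem~\ref{thm:layers} to $G/(X_0\cup\{r\})$, with the contracted vertex as root and terminals $U\setminus X_0$. Let $D_1,\dots,D_L$ be the layers.

\item For $j=L,L-1,\dots,1$, run the following \emph{phase}.
\begin{enumerate}
\item\label{step:filter} In each segment $(X,X')$, let $P$ and $O$ be the terminals of $D_j$ and of $D_{>j}$ that lie in it. Find a set $Y$ that minimizes
\[
\delta(Y)+\tfrac{\tau}{8}\,|P\setminus Y|\qquad\text{subject to}\qquad X\subseteq Y\subseteq X'\setminus O .
\]
This is a mincut in the segment graph, after merging $O$ into the sink and joining the source to each vertex of $P$ with weight $\tau/8$. The terminals in $Y\cap P$ are the \emph{candidates}.

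\item\label{step:split} Process the candidates of each segment one after another. For a candidate $u$, now lying in the segment $(X,X')$, compute $M_u$. If $u$ is settled, do nothing. Otherwise:
\begin{itemize}
\item If $k=2$, form a \emph{side instance}. Its graph is the segment graph with $u$ merged into the contracted $V\setminus X'$, which serves as root. Its anchor is the contracted $X$, and its other terminals are $U\cap(X'\setminus M_u)$. Run $\anch(1)$ on it with the same $\tau$, and update these terminals with the values returned.
\item Insert $M_u$ into the chain between $X$ and $X'$. We call this a \emph{split at $u$}.
\end{itemize}
\end{enumerate}

\item\label{step:final} For each segment $(X,X')$ with $X'$ light, run $\update(v,\delta(X'))$ for all terminals $v$ in it.
\end{enumerate}

Steps~\ref{step:layers} and~\ref{step:split} form valid instances, since contraction does not decrease connectivity.

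\subsection{Correctness}

We first show that the phases settle every terminal.

\begin{lemma}\label{lem:avoid}
If $u$ and $v$ lie in the same segment, $u$ is unsettled and $v$ is settled, then $v\notin M_u$. A split at $u$ settles $u$ and keeps all settled terminals settled.
\end{lemma}

\begin{proof}
Let the segment be $(X,X')$, and suppose $v\in M_u$. Then the light cut $M_u\ne X'$ is admissible for $v$. So $M_v$ is light, and hence $M_v=X'$. By minimality, $X'$ is the only admissible set of least value for $v$, so $\delta(X')<\delta(M_u)$. But $X'$ is admissible for $u$, a contradiction.

After the split, $u$ lies in $(X,M_u)$ and its set $M_u$ is unchanged, so it is settled. A settled terminal $v$ of the old segment now lies in $(M_u,X')$. Its family of admissible sets has shrunk but still contains $X'$. If none of them was light, this remains true. If $X'$ was the only one of least value, this remains true as well.
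\end{proof}

\begin{lemma}\label{lem:settled}
After phase $j$, all terminals of $D_{\ge j}$ are settled.
\end{lemma}

\begin{proof}
By induction, the terminals of $D_{>j}$ are settled when the phase starts. Let $u\in P$ be unsettled at that time. By Lemma~\ref{lem:avoid}, $M_u$ avoids $O$, so $Y\cup M_u$ is feasible in Step~\ref{step:filter}. The set $Y\cap M_u$ is anchored, and so
\[
\delta(Y\cup M_u)\le\delta(Y)+\delta(M_u)-\delta(Y\cap M_u)\le\delta(Y)+0.1\tau .
\]
If $u\notin Y$, then replacing $Y$ by $Y\cup M_u$ would lower the objective by at least $\tau/8-0.1\tau>0$. Hence $u$ is a candidate. By Lemma~\ref{lem:avoid}, processing the candidates settles them and unsettles nobody.
\end{proof}

\begin{lemma}\label{lem:nested}
Every side instance is nested.
\end{lemma}

\begin{proof}
Otherwise it has light anchored cuts $S,S'$ and terminals $x\in S\setminus S'$ and $x'\in S'\setminus S$. Neither $x$ nor $x'$ is the anchor, so both lie in $U\setminus M_u$. View $S$ and $S'$ as cuts of $G$. They contain $a$ and avoid $u$ and $r$. Then $S$, $S'$ and $M_u$ share $a$, and the terminals $x$, $x'$ and $u$ contradict Lemma~\ref{lem:three}.
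\end{proof}

\begin{lemma}\label{lem:equality}
Suppose that $k=2$, or that $k=1$ and the instance is nested. Then $\anch(k)$ returns $\tilde\mu(v)=\mu(v)$ if $\mu(v)\le1.1\tau$, and $\tilde\mu(v)=\infty$ otherwise.
\end{lemma}

\begin{proof}
We prove the case $k=1$ first and use it for $k=2$. Every finite value assigned to $v$ is the value of a light anchored cut containing $v$. So it suffices to show that if $\mu(v)\le1.1\tau$, then some update assigns $\mu(v)$ to $v$.

If $v\in X_0$, this happens in Step~\ref{step:init}. Otherwise let $S$ attain $\mu(v)$. Since $\delta(S\cap X_0)\ge\delta(X_0)$, submodularity gives $\delta(S\cup X_0)\le\delta(S)$. So $\delta(M_v)=\mu(v)$ for the initial chain. Suppose that this equality holds just before a split at a terminal $u$ in the segment of $v$. There are three cases.

\emph{Case 1: $v\in M_u$.} The set $M_u\cup M_v$ is admissible for $u$, so $\delta(M_u\cup M_v)\ge\delta(M_u)$. Hence $\delta(M_u\cap M_v)\le\delta(M_v)$. The intersection is admissible for $v$ after the split, so the equality persists.

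\emph{Case 2: $v\notin M_u$ and $u\in M_v$.} Now $M_u\cap M_v$ is admissible for $u$, and hence $\delta(M_u\cup M_v)\le\delta(M_v)$. The union is admissible for $v$ after the split, so the equality persists.

\emph{Case 3: $v\notin M_u$ and $u\notin M_v$.} Both cuts are light, so the instance is not nested, and $k=2$. Here $v$ is a terminal of the side instance, and $M_v$ is an anchored cut of it. By Lemma~\ref{lem:nested} and the case $k=1$, the recursive call assigns $\mu(v)$ to $v$.

If Case 3 never occurs, then $\delta(M_v)=\mu(v)$ at the end. By Lemma~\ref{lem:settled}, $v$ is then settled. As $M_v$ is light, $M_v=X'$, and Step~\ref{step:final} assigns $\mu(v)$ to $v$.
\end{proof}

\subsection{Running Time}

\begin{lemma}\label{lem:two}
In each phase, each segment has at most two candidates.
\end{lemma}

\begin{proof}
Let $h=|Y\cap P|$. Comparing $Y$ with the feasible set $X$ gives $\delta(Y)\le\delta(X)+h\tau/8$. The set $Y\setminus X$ avoids $X_0$, $r$ and $D_{>j}$, and $X$ is light. By \eqref{eq:layer},
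\[
0.9\tau h\le\delta(Y\setminus X)\le\delta(Y)+\delta(X)\le2.2\tau+h\tau/8 .
\]
Therefore $h<3$.
\end{proof}

The graph of a segment has the edges inside $X'\setminus X$, at most two more edges for each vertex of $X'\setminus X$, and at most one edge between the two contracted vertices. So at any time the segment graphs have $O(n)$ vertices and $O(m)$ edges in total. A split builds the two new segment graphs from the old one in linear time.

By Lemma~\ref{lem:two}, a phase costs $O(1)$ max-flows and, if $k=2$, two batches of side instances, each of total size $O(n)$ vertices and $O(m)$ edges. Thus $\anch(1)$ costs $O(\log^2 n)$ max-flows, dominated by Step~\ref{step:layers}. It follows that $\anch(2)$ costs $O(\log^3 n)$ max-flows. With Lemma~\ref{lem:equality}, this proves Theorem~\ref{thm:anchor}.

\section{Constructing Layers}\label{sec:layers}

To find one layer, we try $O(\log n)$ sets of sources, with all other terminals as sinks. The sets come from an error-correcting code, so that two terminals are rarely sources together. Explicit codes of constant rate and large distance (e.g., \cite{ABNNR92}) give the following.

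\begin{lemma}[Codes]\label{lem:code}
There is a constant $q$ such that, for every $n\ge 2$, one can assign to $n$ items words in $[q]^t$ with $t=O(\log n)$, any two of which agree in at most $t/20$ positions. Each word is computed deterministically in $\polylog(n)$ time.
\end{lemma}

\begin{lemma}[One Layer]\label{lem:onelayer}
Given an instance $(G,r,A,\tau)$ with $A\neq\emptyset$, at a cost of $O(\log n)$ max-flows one can find $D\subseteq A$ with $|D|\ge|A|/(2q)$, and a feasible flow with net outflow $0.9\tau$ at each vertex of $D$ and zero at each vertex outside $A\cup\{r\}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Start with $A=U$. While $A\ne\emptyset$, apply Lemma~\ref{lem:onelayer}, make $D$ the next layer, and remove it from $A$. This ends after $O(\log n)$ iterations, and in iteration $j$ we have $A=D_{\ge j}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:onelayer}]
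Assign words to the terminals by Lemma~\ref{lem:code}. For each of the $qt$ pairs $f$ of a position and a symbol, let $A_f$ be the set of terminals whose word has that symbol in that position. Each terminal lies in $t$ of these sets, and two terminals lie together in at most $g=\lfloor t/20\rfloor$ of them.

For each $f$, join a new source to every vertex of $A_f$ by an edge of weight $0.9\tau$, and merge $(A\setminus A_f)\cup\{r\}$ into a sink. Compute a maximum flow and a mincut, and let $X_f\subseteq V$ be the source side of the cut without the source itself. The edges from the source to $A_f\setminus X_f$ cross the mincut, so they are saturated. Hence the flow, viewed on the edges of $G$, has the required net outflows for $D=A_f\setminus X_f$. It remains to show that one of these sets is large.

For a vertex $x$ let $y(x)=\{f: x\in X_f\}$. For $a\in A$ let $t_a=|y(a)|$. Note that $y(r)=\emptyset$ and that $y(a)\subseteq\{f:a\in A_f\}$. The mincut has value $\delta(X_f)+0.9\tau|A_f\setminus X_f|$, while the source alone has value $0.9\tau|A_f|$. So $\delta(X_f)\le0.9\tau|A_f\cap X_f|$, and summing over $f$ gives
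\begin{equation}\label{eq:upper}
\sum_f\delta(X_f)\le0.9\tau\sum_{a\in A}t_a .
\end{equation}

For a lower bound on the same sum, consider the pseudometric $d(x,x')=|y(x)\triangle y(x')|$. It satisfies $\sum_f\delta(X_f)=\sum_{xx'\in E}w(xx')\,d(x,x')$. Put $\rho_a=\max\{0,t_a-g\}$. For distinct $a,b\in A$ we have $|y(a)\cap y(b)|\le g$, and so
\begin{equation}\label{eq:far}
d(a,b)\ge\rho_a+\rho_b .
\end{equation}
Consider the balls $B_{a,h}=\{x:d(a,x)<h\}$ for $a\in A$ and $h=1,\dots,\rho_a$. Each contains $a$, and each avoids $r$ because $d(a,r)=t_a\ge\rho_a$. So each has value at least $\tau$.

We claim that an edge $xx'$ crosses at most $d(x,x')$ of these balls. The vertex $x$ lies in $\pi_a(x)=\max\{0,\rho_a-d(a,x)\}$ of the nested balls around $a$. So the edge crosses $\sum_a|\pi_a(x)-\pi_a(x')|$ balls. By \eqref{eq:far}, each vertex has $\pi_a>0$ for at most one $a$. If at most one terminal contributes to the sum, the claim is the triangle inequality. Otherwise $\pi_a(x)>0$ and $\pi_b(x')>0$ for some $a\ne b$, and the sum equals
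\[
\rho_a+\rho_b-d(a,x)-d(b,x')\le d(a,b)-d(a,x)-d(b,x')\le d(x,x').
\]
This proves the claim. It follows that
\begin{equation}\label{eq:lower}
\sum_f\delta(X_f)\ge\sum_{a,h}\delta(B_{a,h})\ge\tau\sum_{a\in A}\rho_a\ge\tau\Big(\sum_{a\in A}t_a-\frac{t|A|}{20}\Big).
\end{equation}

By \eqref{eq:upper} and \eqref{eq:lower}, $\sum_a t_a\le t|A|/2$. Therefore $\sum_f|A_f\setminus X_f|=t|A|-\sum_at_a\ge t|A|/2$, and one of the $qt$ sets $A_f\setminus X_f$ has size at least $|A|/(2q)$.
\end{proof}

\section{Single-Source Mincuts without an Anchor}\label{sec:ssmc}

This section proves Theorem~\ref{thm:ssmc}. We use two known tools and one standard fact.

\begin{lemma}[Isolating Cuts \cite{LP20,AKT21}]\label{lem:iso}
Given disjoint nonempty vertex sets $U_1,\dots,U_h$ with $h\ge2$, at a cost of $O(\log h)$ max-flows one can find disjoint cuts $I_1,\dots,I_h$ such that $I_i$ has least value among the cuts that contain $U_i$ and avoid every other $U_j$.
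\end{lemma}

\begin{lemma}[Path Decomposition, by the dynamic trees of \cite{ST83}]\label{lem:paths}
Every flow $\psi$ is a sum of cycle flows and $O(m)$ path flows, all using edges in the direction of $\psi$, where each path goes from a vertex of positive net outflow to a vertex of negative net outflow. The endpoints and values of the paths can be listed deterministically in $O(m\log n)$ time.
\end{lemma}

\begin{lemma}[Laminarity]\label{lem:laminar}
If $u\in S_v$ then $S_u\subseteq S_v$. If $u\notin S_v$ and $v\notin S_u$ then $S_u\cap S_v=\emptyset$.
\end{lemma}

\begin{proof}
In the first case $S_u\cup S_v$ is a $(v,r)$-cut, so by submodularity $S_u\cap S_v$ is a $(u,r)$-mincut. In the second case $S_v\setminus S_u$ is a $(v,r)$-cut, so by posimodularity $S_u\setminus S_v$ is a $(u,r)$-mincut. Both claims now follow from the minimality of $S_u$.
\end{proof}

\subsection{Finding the Top of a Cut}

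Fix layers and flows as in Theorem~\ref{thm:layers}.

\begin{lemma}\label{lem:vote}
For each $i$, one can compute in deterministic $\tO(m)$ time disjoint sets $U_a\subseteq U$ for $a\in D_i$, with $a\in U_a$, such that every light cut $S$ that avoids $r$ and has top $a\in D_i$ satisfies $S\cap U\subseteq U_a$.
\end{lemma}

\begin{proof}
We give each terminal a label in $D_i\cup\{\bot\}$, and let $U_a$ be the set of terminals with label $a$. Each $a\in D_i$ has label $a$. The root and the terminals of $D_{>i}$ have label $\bot$.

For $j=i-1,\dots,1$, apply Lemma~\ref{lem:paths} to the flow $\psi=\varphi_j-\varphi_i$. Its net outflow is $0.9\tau$ at each $v\in D_j$, and zero outside $D_{\ge j}\cup\{r\}$. So the paths that start at $v\in D_j$ have total value $0.9\tau$. They end in $D_{>j}\cup\{r\}$, at vertices that already have labels. If more than half of this value ends at vertices with the same label, give that label to $v$. Otherwise give $v$ the label $\bot$.

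Let $S$ be as in the lemma. Its only vertex in $D_{\ge i}\cup\{r\}$ is $a$, so the net flow of $\varphi_i$ out of $S$ is $0.9\tau$. On every edge, the feasibility of $\varphi_j$ and $\varphi_i$ gives $\max\{0,\psi(x,y)\}\le w(xy)-\varphi_i(x,y)$. Hence the paths of $\psi$ that ever leave $S$ have total value at most
\[
\sum_{xy\in E:\ x\in S,\ y\notin S}\big(w(xy)-\varphi_i(x,y)\big)=\delta(S)-0.9\tau\le0.2\tau .
\]
So for $v\in S\cap D_j$, at least $0.7\tau$ of the value of its paths ends in $S\cap D_{>j}$. By downward induction on $j$, all terminals there have label $a$. Thus $v$ gets label $a$.
\end{proof}

\subsection{Computing the Values}

For each $i$, apply Lemma~\ref{lem:iso} to the sets $U_a$ with $a\in D_i$, together with $\{r\}$. Let $I_a\supseteq U_a$ be the resulting cuts, and let $G_a=G/(V\setminus I_a)$. Apply Theorem~\ref{thm:anchor} to $G_a$, with the contracted vertex as root, terminals $U_a$ and anchor $a$. For $v\in U_a$, let $\mu_a(v)$ be the value found, or $\infty$ if there is none.

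For a fixed $i$ the cuts $I_a$ are disjoint, so the graphs $G_a$ have $O(n)$ vertices and $O(m)$ edges in total. There are $O(\log n)$ layers, so the whole computation costs $O(\log^4 n)$ max-flows.

\begin{lemma}\label{lem:values}
We always have $\mu_a(v)\ge\lambda(v,r)$. If $S_v$ is light and has top $a$, then $v\in U_a$ and $\mu_a(v)=\lambda(v,r)$.
\end{lemma}

\begin{proof}
A finite $\mu_a(v)$ is the value of a $(v,r)$-cut of $G$. Now let $S_v$ be light with top $a\in D_i$. By Lemma~\ref{lem:vote}, $S_v\cap U\subseteq U_a$. So $S_v\cup I_a$ contains $U_a$, and avoids $r$ and the other sets of layer $i$. Hence $\delta(S_v\cup I_a)\ge\delta(I_a)$, and by submodularity $\delta(S_v\cap I_a)\le\delta(S_v)$. Since $v\in S_v\cap I_a$, minimality gives $S_v\subseteq I_a$. So $S_v$ is a cut of $G_a$ that contains $a$ and $v$.
\end{proof}

Thus $\min_a\mu_a(v)$ equals $\lambda(v,r)$ when $S_v$ is light, and is $\infty$ otherwise.

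\subsection{Computing the Cuts}

\begin{proof}[Proof of Theorem~\ref{thm:ssmc}]
We break ties by a standard perturbation. Form $G'$ by multiplying all weights by $20n$ and adding an edge of weight $1$ from each terminal to $r$. A cut $S$ that avoids $r$ has value $\delta'(S)=20n\,\delta(S)+|S\cap U|$ in $G'$. Since $|S\cap U|<n$, every $(v,r)$-mincut of $G'$ is a $(v,r)$-mincut of $G$, and so contains $S_v$. It follows that $S_v$ is also the minimal $(v,r)$-mincut of $G'$, and that every $(v,r)$-mincut of $G'$ has the same terminals as $S_v$.

Run the computation above on the instance $(G',r,U,20n\tau)$. If $S_v$ is very light in $G$, then $\delta'(S_v)\le21n\tau+n\le22n\tau$, so it is light in the new instance. We therefore learn $\delta'(S_v)$. Division with remainder by $20n$ gives $\delta(S_v)$ and $|S_v\cap U|$, and we discard the terminals with $\delta(S_v)>1.05\tau$. This proves (a).

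For (b), call $v$ \emph{eligible} if $S_v$ is very light and $|S_v\cap U|\le z$. Say that $a$ \emph{certifies} an eligible terminal $v\in U_a$ if $\mu_a(v)=\delta'(S_v)$. In that case some $(v,r)$-mincut of $G'$ contains $a$ and lies inside $I_a$. Hence $a\in S_v\subseteq I_a$.

For each $a$ that certifies some terminal, choose such a terminal $u$ with $|S_u\cap U|$ largest. Compute $S_u$ as the minimal mincut between $u$ and the root in $G'/(V\setminus I_a)$. This costs one max-flow per layer, and produces a list of cuts of total size $O(n\log n)$.

Every maximal member $S_v$ of the family in (b) is on this list. Indeed, by Lemma~\ref{lem:values} its top $a$ certifies $v$. The cut $S_u$ chosen for $a$ also contains $a$, so $S_u\subseteq S_v$ by Lemma~\ref{lem:laminar} and maximality. Since $|S_u\cap U|\ge|S_v\cap U|$, we get $v\in S_u$, and so $S_u=S_v$.

Finally, scan the list by decreasing size and keep each cut that is disjoint from those already kept. By Lemma~\ref{lem:laminar}, this leaves exactly the maximal members.
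\end{proof}

\section{Choosing a Pivot}\label{sec:pivot}

This section proves Theorem~\ref{thm:decomp}. Here the \emph{terminals} are the vertices of $R$, and every cut that separates two terminals has value at least $\tau$. We want a root that lies on the larger side of most very light mincuts. Mincut computations cannot enforce a size constraint directly, so we first find three terminals that can stand in for one.

\subsection{Three Terminals Far Apart}

\begin{lemma}\label{lem:far}
At a cost of $O(\log^3 n)$ max-flows one can find distinct $b_1,b_2,b_3\in R$ such that every very light cut containing at least two of them has more than $|R|/40$ terminals.
\end{lemma}

\begin{proof}
Form $G^*$ by multiplying all weights by $|R|$ and joining a new root $r^*$ to each terminal with weight $2\tau$. A cut $S\subseteq V$ has value $\delta^*(S)=|R|\,\delta(S)+2\tau|S\cap R|$ in $G^*$. This is at least $\tau|R|$ if $S$ separates two terminals, and at least $2\tau|R|$ if $S\supseteq R$. So $(G^*,r^*,R,\tau|R|)$ is an instance.

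For $b\in R$, let $N(b)$ consist of $b$ and all terminals that lie together with $b$ in some light cut $S\subseteq V$ of this instance. Theorem~\ref{thm:anchor} computes $N(b)$. Such a cut cannot contain all of $R$. So $\delta(S)\ge\tau$, and therefore $|S\cap R|\le|R|/20$. By Lemma~\ref{lem:three}, $|N(b)|\le\max\{1,|R|/10\}$. As $|R|\ge3$, we can take any $b_1$, then $b_2\notin N(b_1)$, and then $b_3\notin N(b_1)\cup N(b_2)$.

A very light cut $S$ of $G$ with at most $|R|/40$ terminals has $\delta^*(S)\le1.05\tau|R|+0.05\tau|R|$, so it is light in the new instance. If it contained $b_i$ and $b_j$ with $i<j$, we would have $b_j\in N(b_i)$, which is false.
\end{proof}

Call a cut \emph{minor} if it contains at most one of $b_1,b_2,b_3$. Exactly one side of every cut is minor. Applying Lemma~\ref{lem:far} to the complement shows that
\begin{equation}\label{eq:minor}
\text{every very light minor cut has fewer than } \tfrac{39}{40}|R| \text{ terminals.}
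\end{equation}

\subsection{The Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
For $k\in\{1,2,3\}$ let $B_k=\{b_1,b_2,b_3\}\setminus\{b_k\}$. A cut is minor exactly when it avoids some $B_k$. Apply Theorem~\ref{thm:ssmc}(a) to $G/B_k$, with the contracted vertex as root and terminals $R\setminus B_k$. Write $S^k_v$ for the minimal mincuts of this instance.

For $v\in R$, let $\key(v)$ be the lexicographically least triple
\[
\big(\delta(S^k_v),\ k,\ |S^k_v\cap R|\big)
\]
over all $k$ such that $v\notin B_k$ and $S^k_v$ is very light. Let $T_v$ be the cut that attains it. If there is no such $k$, put $\key(v)=\infty$. Thus $\key(v)$ is finite exactly when $v$ lies in a very light minor cut, and then $T_v$ is such a cut of least value.

The pivot $r$ is a terminal with the largest key. Apply Theorem~\ref{thm:ssmc}(b) to $(G,r,R\setminus\{r\},\tau)$ with $z=\frac{39}{40}|R|$, and let $\mathcal S$ be the result. The total cost is $O(\log^4 n)$ max-flows, and property (a) is immediate. For property (b) there are two cases.

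\emph{Case 1: $\key(r)=\infty$.} Let $v\in R\setminus\{r\}$ have $\lambda(v,r)\le1.05\tau$. The complement of $S_v$ is very light and contains $r$, so it is not minor. Hence $S_v$ is minor, and by \eqref{eq:minor} it lies in a member of $\mathcal S$. So all $v\in R'\setminus\{r\}$ have $\lambda(v,r)>1.05\tau$.

\emph{Case 2: $\key(r)$ is finite.} Then all keys are finite. We show that $\mathcal S$ covers every $v\in R\setminus T_r$. By \eqref{eq:minor}, this gives $|R'|\le|T_r\cap R|<\frac{39}{40}|R|$.

First, $r\notin T_v$. Suppose instead that $r\in T_v=S^k_v$. Then $\delta(S^k_r)\le\delta(S^k_v)$, and $S^k_r\subseteq S^k_v$ by Lemma~\ref{lem:laminar}. So
\[
\key(r)\le\big(\delta(S^k_r),\,k,\,|S^k_r\cap R|\big)\le\key(v)\le\key(r).
\]
Equality holds throughout. Hence $T_r=S^k_r$, and this cut has the same terminals as $T_v$. This contradicts $v\notin T_r$.

So $T_v$ is a very light $(v,r)$-cut, and therefore $S_v$ is very light too. The minor side of $S_v$ contains $v$ or $r$, which gives
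\[
\delta(S_v)\ge\min\{\delta(T_v),\delta(T_r)\}=\delta(T_v).
\]
Thus $T_v$ is a $(v,r)$-mincut, and $S_v\subseteq T_v$. By \eqref{eq:minor}, $S_v$ has at most $z$ terminals, so it lies in a member of $\mathcal S$.
\end{proof}

\section{Conclusion}

We have shown that a Gomory-Hu tree of a weighted graph reduces deterministically to poly-logarithmically many max-flows, with near-linear additional work. A near-linear algorithm for all pairs now depends only on a near-linear max-flow algorithm for one pair.

Two questions remain. First, the number of calls contains a factor $\log(nW)$, one round for each range of cut values. We do not know whether $\polylog(n)$ calls suffice for arbitrary real weights. Second, Lemmas~\ref{lem:three} and~\ref{lem:onelayer} use the fact that edges have two ends. It would be interesting to find a reduction of the same strength for weighted hypergraphs, or for symmetric submodular functions.

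\end{document}
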